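\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\ux}{\underline{x}}
\newcommand{\eps}{\epsilon}
\newcommand{\Lip}{\operatorname{Lip}}

\title{The pressure function determines the limit laws\\ of hyperbolic equilibrium states}
\author{Claude}
\date{Autonomous unpublished manuscript}

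\begin{document}
\maketitle

\begin{abstract}
We establish the link between the pressure function and limit theorems for hyperbolic equilibrium states of arbitrary $C^{1+\alpha}$ diffeomorphisms and flows without fixed points, in any dimension. The observables along which the right derivative of the pressure equals the mean form a convex cone. We show that this cone always has interior points. For each of them, the pressure determines the distributional limits of the ergodic integrals (Gaussian, stable, or along subsequences) and the tail of the return time of a Young tower. For SRB measures of $C^\infty$ three-dimensional flows and surface diffeomorphisms, a change of temperature is always such a direction. No local normal form, tail estimate or spectral gap is assumed.
\end{abstract}

\section{Introduction and summary of the main results}

This paper concerns the relation between thermodynamic formalism and limit theorems for non-uniformly hyperbolic flows and diffeomorphisms. If $\mu$ is an equilibrium state for a potential $\phi$, one expects the germ of $s\mapsto\cP(\phi+s\psi)$ at $0$ to act as a cumulant generating function for the ergodic integrals of $\psi$. We prove this for general hyperbolic equilibrium states, including those at a phase transition.

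For uniformly hyperbolic systems the pressure is analytic, and its second derivative is the variance in the Central Limit Theorem (CLT). At a phase transition the expansion may contain a term $s^\beta$ with $1<\beta<2$. Sarig \cite{S06} showed that such a term is equivalent to a stable law, for countable Markov shifts and observables with a one-sided bound at infinity. Bruin, Terhesiu and Todd \cite{BTT} brought this circle of ideas to flows on manifolds. Their examples are almost Anosov flows, given by an explicit vector field near a neutral periodic orbit. A first integral yields the tail of the roof function, the induced observable is assumed to behave like a power of the roof function, and the limit law is matched with the pressure of the induced potential.

In both works one must know in advance how the long excursions behave. For a general smooth system this information is not available. Symbolic models \cite{S13,BO18,BCS22a,BCL,LMN,LL26,BCLLY} and Young towers \cite{CLP} exist in great generality, but they come without tail estimates. Statistical properties have been derived from such models under strong positive recurrence \cite{BCS25,LuY26,LL26}. That condition produces a spectral gap, and so excludes the critical behaviour studied in \cite{S06,BTT}.

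Here we assume only that $\mu$ is a hyperbolic equilibrium state of positive entropy. The pressure in the direction $\psi$ can describe fluctuations under $\mu$ only if its right derivative at $0$ is $\int\psi\,d\mu$. This condition defines a closed convex cone of observables. Theorem~\ref{thm-cone} shows that the cone has non-empty interior. For every $\psi$ in the interior, Theorem~\ref{thm-limit} identifies the rescaled pressure of the flow itself with the Laplace exponent of the limit law. In particular, a non-degenerate limit law exists if and only if the non-linear part of the pressure is regularly varying with index larger than $1$. Theorem~\ref{thm-tail} deals with transitions of every order: the pressure has an expansion to order $\beta$ exactly when a Young tower has tails of order $\beta$, and it continues analytically exactly when these tails are exponential. Thus the critical exponent does not depend on $\psi$, and it controls the fluctuations of all observables.

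The classical parameter in this subject is the temperature. Theorem~\ref{thm-temp} shows that it gives an interior direction for \emph{every} SRB measure of a $C^\infty$ three-dimensional flow without fixed points or a $C^\infty$ surface diffeomorphism. For these systems, which include smooth almost Anosov flows with any type of degeneracy, all of the above can be read from the geometric pressure just below $t=1$.

The main step is to prove, for any interior direction, a substitute for the one-sided hypotheses of \cite{S06,BTT}: apart from an exponentially small set of excursions, the integral of $\psi$ over an excursion falls short of its mean by a fixed proportion of the duration (Proposition~\ref{prop-gap}). This uses the control of Pesin blocks in symbolic codings due to Buzzi, Crovisier and Sarig \cite{BCS25}. The subsequent perturbation of eigenvalues follows the pattern of \cite{AD01,S06,BTT}, except that the analytic case needs a new argument of Pringsheim type. Theorem~\ref{thm-temp} builds on Burguet's subdivision of curves \cite{B12,B24} and on the relation between entropy and exponents found in \cite{BCS22b}; see \cite{Za25,BLY} for related results on flows with large entropy.

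We make no claim about observables on the boundary of the cone, which is nowhere dense. Our observables are bounded, whereas \cite{BTT} also allows some unbounded ones.

\paragraph{Organisation of the paper:}
Section~\ref{sec-setup} describes the setting and states the results. Section~\ref{sec-back} recalls the symbolic model and its induced map. Section~\ref{sec-loops} analyses long excursions. The asymptotics of the pressure are obtained in Section~\ref{sec-pressure} and the limit laws in Section~\ref{sec-limit}. Appendix~\ref{sec-srb} proves Theorem~\ref{thm-temp}.

\paragraph{Notation:}
We write $A\ll B$ or $A=O(B)$ if $|A|\le CB$ for a constant $C$, and $A\asymp B$ if $C^{-1}B\le A\le CB$. The relation $A\sim B$ means $A/B\to1$, and $\to^d$ denotes convergence in distribution. Measures on compact spaces carry the weak$^*$ topology.

\section{The setup for hyperbolic equilibrium states}\label{sec-setup}

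\subsection{Observables, pressure and the cone of $\mu$}

Let $M$ be a closed Riemannian manifold. Throughout, $\Phi_t$ is either the flow of a nowhere vanishing $C^{1+\alpha}$ vector field $V$, or the sequence of iterates of a $C^{1+\alpha}$ diffeomorphism. In the second case times are integers and time integrals are sums. Put $\cN=TM/\R V$ for a flow and $\cN=TM$ for a diffeomorphism, and let $\Psi_t$ be the action of $D\Phi_t$ on $\cN$. An ergodic measure is \emph{$\chi$-hyperbolic} if the Lyapunov exponents of $\Psi_t$ lie outside $[-\chi,\chi]$, and \emph{hyperbolic} if this holds for some $\chi>0$.

Fix an ergodic hyperbolic probability measure $\mu$ of positive entropy, with Oseledets splitting $\cN=E^u\oplus E^s$. Its \emph{homoclinic class} $\cH$ consists of the ergodic hyperbolic measures $\nu$ for which the unstable manifolds of $\nu$-typical orbits meet the stable manifolds of $\mu$-typical orbits transversally, and vice versa \cite{BCS22a,BCL}.

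Let $\hat M$ be the compact space of triples $(x,E,E')$, where $E,E'\subset\cN_x$ are subspaces of the same dimensions as $E^u,E^s$. It carries the induced flow $\hat\Phi_t$. Each $\nu\in\cH$ has an ergodic lift $\hat\nu$, its image under $x\mapsto(x,E^u_x,E^s_x)$. An \emph{observable} is a real H\"older function on $\hat M$. Examples are the H\"older functions on $M$, and the geometric potential, whose time integrals are $-\log|\det\Psi_T|_{E^u}|$. We write
\[
\nu(\psi)=\int\psi\,d\hat\nu,\qquad \psi_T=\int_0^T\psi\circ\hat\Phi_t\,dt,\qquad
\cP(\psi)=\sup_{\nu\in\cH}\{h(\nu)+\nu(\psi)\},
\]
and regard $\psi_T$ as a random variable on $(M,\mu)$. The supremum is restricted to $\cH$ because other homoclinic classes carry no information about $\mu$.

Our standing assumption is that $\mu$ is an \emph{equilibrium state} for an observable $\phi$, that is, $h(\mu)+\mu(\phi)=\cP(\phi)$. This covers hyperbolic equilibrium states of H\"older potentials on $M$ in the usual sense. Taking the geometric potential, it also covers all hyperbolic SRB measures. Set
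\[
Q_\psi(s)=\cP(\phi+s\psi)-\cP(\phi)-s\mu(\psi),\qquad s\ge0 .
\]
This function is convex and non-negative, and $Q_\psi(0)=0$. Define
\[
\cC=\{\psi:\ Q_\psi(s)=o(s)\text{ as }s\to0^+\}.
\]
The map $\psi\mapsto\lim_{s\to0^+}Q_\psi(s)/s$ is sublinear and Lipschitz in the supremum norm. Hence $\cC$ is a closed convex cone in the space of observables with that norm. We say that $\psi$ \emph{selects} $\mu$ if it lies in the interior of $\cC$. An open and dense set of observables thus either select $\mu$ or give the pressure a slope different from $\mu(\psi)$.

\subsection{Main results}

\begin{thm}\label{thm-cone}
There exist observables that select $\mu$. An observable $\psi$ selects $\mu$ if and only if the following holds.
\begin{itemize}
\item[\bf(S)] If $\nu_k\in\cH$ satisfy $h(\nu_k)+\nu_k(\phi)\to\cP(\phi)$ and $\liminf_k\nu_k(\psi)\ge\mu(\psi)$, then $\hat\nu_k\to\hat\mu$.
\end{itemize}
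\end{thm}

\begin{thm}\label{thm-limit}
Suppose that $\psi$ selects $\mu$. Put $Q=Q_\psi$ and $S_T=\psi_T-T\mu(\psi)$. If $Q$ vanishes near $0$, then $(S_T)$ is tight. Otherwise define $s_T>0$ by $TQ(s_T)=1$. The following hold as $T\to\infty$, with respect to $\mu$.
\begin{itemize}
\item[(a)] The family $(s_TS_T)$ is tight. Along any sequence of times, it converges in distribution if and only if $TQ(us_T)$ converges for every $u>0$. The limit $W$ is characterised by
\[
\log\E\, e^{uW}=\lim TQ(us_T),\qquad u>0 .
\]
\item[(b)] There is $b(T)\to\infty$ such that $S_T/b(T)$ has a non-constant distributional limit if and only if $Q$ is regularly varying at $0$ with index $\beta>1$. In that case $\beta\le2$, and $s_TS_T\to^dG_\beta$, where $G_\beta$ is the stable law with $\E\,e^{uG_\beta}=e^{u^\beta}$.
\item[(c)] For $\sigma>0$, we have $S_T/\sqrt T\to^dN(0,\sigma^2)$ if and only if $Q(s)\sim\sigma^2s^2/2$.
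\end{itemize}
\end{thm}

In Section~\ref{sec-back} we model $(\Phi_t,\mu)$ by a Young tower, with Gibbs--Markov quotient map $(Y,F,m)$ and return time $\tau$. The tower does not depend on $\psi$.

\begin{thm}\label{thm-tail}
Suppose that $\psi$ selects $\mu$, and put $Q=Q_\psi$. The following hold as $s\to0^+$.
\begin{itemize}
\item[(a)] Either $Q$ vanishes near $0$, or $Q(s)\asymp\int\min\{s\tau,s^2\tau^2\}\,dm$.
\item[(b)] Let $\beta>1$. There is a polynomial $p$ with $Q(s)=p(s)+O(s^\beta)$ if and only if
\[
m(\tau>t)=O(t^{-\beta})\quad(\text{for }\beta\notin\N),\qquad \tau\in L^\beta(m)\quad(\text{for }\beta\in\N).
\]
\item[(c)] The germ of $Q$ extends analytically across $0$ if and only if $m(\tau>t)$ decays exponentially.
\end{itemize}
\end{thm}

\begin{cor}\label{cor-all}
Let $\psi$ select $\mu$, and let $g,g'$ be arbitrary observables.
\begin{itemize}
\item[(a)] If $Q_\psi$ does not vanish near $0$, then $s_T(g_T-T\mu(g))$ is tight.
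\item[(b)] If $Q_\psi(s)=O(s^2)$, then $g$ satisfies the CLT, possibly with variance zero.
\item[(c)] For a diffeomorphism with $\mu$ mixing, the correlations of $g$ and $g'$ are $O(n^{-(\beta-1)})$ if $Q_\psi$ has an expansion as in Theorem~\ref{thm-tail}(b). They decay exponentially if $Q_\psi$ extends analytically across $0$.
\item[(d)] If $s\mapsto\cP(\phi+sg)$ is differentiable at $0$ for every $g$, then it is analytic at $0$ for every $g$, and $\tau$ has an exponential tail.
\end{itemize}
\end{cor}

\begin{thm}\label{thm-temp}
Let $\Phi_t$ be a $C^\infty$ three-dimensional flow without fixed points, or a $C^\infty$ surface diffeomorphism. Let $\mu$ be any ergodic SRB measure with a positive exponent, and let $\phi$ be the geometric potential. Then $-\phi$ selects $\mu$.
\end{thm}

Writing $\lambda$ for the positive exponent, the preceding results therefore apply to all these systems with
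\[
Q(s)=\cP((1-s)\phi)-\lambda s,\qquad S_T=\log\|\Psi_T|_{E^u}\|-\lambda T .
\]

\begin{rmk}
Condition (S) is easy to check when the splitting is continuous. Suppose that $\Phi_t$ is $C^\infty$, that the Oseledets bundles of the measures in $\cH$ are restrictions of continuous bundles on $M$, and that $\mu$ is an equilibrium state among all invariant measures. Entropy is upper semicontinuous \cite{N89}, so the sequences in (S) accumulate only on equilibrium states. Hence $\psi$ selects $\mu$ if $\nu(\psi)<\mu(\psi)$ for every other ergodic equilibrium state $\nu$. For an almost Anosov flow whose only other ergodic equilibrium state lies on the neutral orbit, it suffices that the average of $\psi$ over that orbit is smaller than $\mu(\psi)$.
\end{rmk}

\section{Background on symbolic models}\label{sec-back}

Subtracting a constant from $\phi$, we assume that $\cP(\phi)=0$. Put $\cF(\nu)=h(\nu)+\nu(\phi)$, so that $\cF\le0$ on $\cH$ and $\cF(\mu)=0$.

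\subsection{Coding of the homoclinic class}

Fix $\chi>0$ such that $\mu$ is $3\chi$-hyperbolic. For $\eps,K>0$, the \emph{Pesin block} $B_{\eps,K}$ is the set of points $x$ whose orbit carries an invariant splitting $\cN=E^u\oplus E^s$ with
\begin{equation}\label{eq-pesin}
\|\Psi_u|_{E^s(\Phi_tx)}\|,\ \|\Psi_{-u}|_{E^u(\Phi_tx)}\|\le Ke^{-2\chi u+\eps|t|}\qquad\text{for all $t$ and all }u\ge0 .
\end{equation}

We use the following coding theorem. There are an irreducible, locally compact, two-sided countable Markov shift $(\Sigma,\sigma)$, a H\"older function $r$ bounded away from $0$ and $\infty$ (with $r\equiv1$ for diffeomorphisms), and a H\"older map $\hat\pi:\Sigma\to\hat M$ with $\hat\pi\circ\sigma=\hat\Phi_r\circ\hat\pi$. Let $\pi:\Sigma\to M$ be the first component of $\hat\pi$. Then:
\begin{itemize}
\item[\bf(H1)] If $\nu_\Sigma$ is an ergodic probability measure on $\Sigma$, its normalised suspension under $r$ projects to $\hat\nu$ for some $\nu\in\cH$, and $h(\nu)=h(\nu_\Sigma)/\int r\,d\nu_\Sigma$. We call $\nu_\Sigma$ a \emph{symbolic lift} of $\nu$.
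\item[\bf(H2)] Every $\chi$-hyperbolic $\nu\in\cH$ has a symbolic lift.
\item[\bf(H3)] There is $\eps>0$ such that for each $K$ there is a finite set of symbols $A_K$ with the following property. Outside a set that is null for all invariant probability measures, if $\Phi_t\pi(\ux)\in B_{\eps,K}$ for some $0\le t<r(\ux)$, then $x_0\in A_K$.
\end{itemize}

For diffeomorphisms this is proved in \cite{BCS25}, building on \cite{S13,BO18,BCS22a}; (H3) is part of what is called there the bornological property. For flows, the coding with (H1) and (H2) is constructed in \cite{BCL} in dimension three and in \cite{LMN,LL26} in any dimension.

Property (H3) follows from these constructions for flows in the same way as for maps; compare the strongly positively recurrent codings in \cite{LL26}. We recall how. Let $c(x)$ be the norm of the inverse Lyapunov change of coordinates with rate $\chi$. Up to a constant, the tempered chart size at $x$ is $\inf_te^{\eps_0|t|}c(\Phi_tx)^{-b}$, for fixed $\eps_0,b>0$. The inverse theorem of the construction says that, for a sequence $\ux$ recurrent in both directions, the rectangle $x_0$ belongs to a chart whose size is comparable to the tempered size at $\pi(\ux)$. Only finitely many charts exceed a given size (discreteness), and each contains finitely many rectangles (local finiteness). Finally, \eqref{eq-pesin} gives $c(\Phi_tx)\le C_Ke^{C\eps|t|}$ on $B_{\eps,K}$, with $C$ independent of $\eps$ and $K$. So the tempered size is bounded below on $B_{\eps,K}$, and on its images for bounded times, once $Cb\eps\le\eps_0$.

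\subsection{The induced map and its transfer operator}

For an observable $g$, put $g_\Sigma=\int_0^rg\circ\hat\Phi_t\circ\hat\pi\,dt$. This is a bounded H\"older function. By Sinai's lemma, it differs by the coboundary of a bounded H\"older function from a function $g^+$ of the future coordinates. For $g=1$ we obtain a function $r^+$. Replacing $r^+$ by a long Birkhoff average, we may assume $\inf r^+>0$.

By (H1), any symbolic lift of $\mu$ is an equilibrium state for $\phi^+$, with pressure zero. By \cite{BS03} such a measure $\mu_\Sigma$ is unique, and its one-sided version is the Ruelle--Perron--Frobenius measure of $\phi^+$. In particular, it charges every cylinder.

Fix a symbol $a$, and let $\cW$ be the set of first return \emph{loops} at $a$. The first return map to $[a]$ in the one-sided shift is the full shift $F$ on $Y=\cW^{\N}$. Let $m$ be the probability measure induced on $Y$ by $\mu_\Sigma$. On the cylinder $[w]$ of a loop of length $|w|$, put
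\[
\bar g=\sum_{j<|w|}g^+\circ\sigma^j,\qquad\tau=\sum_{j<|w|}r^+\circ\sigma^j .
\]
Let $\tau^*=\int\tau\,dm<\infty$. Give $Y$ the metric $\theta^{\text{separation time}}$, with $\theta<1$ close enough to $1$ for the observables in use. Summing a geometric series, and using the Gibbs property of $m$, we have
\begin{equation}\label{eq-induced}
\inf\tau>0,\qquad|\bar g|\ll\tau,\qquad\sup_w\Lip(\bar g|_{[w]})<\infty,\qquad m[w]\asymp e^{\bar\phi}\ \text{ on }[w].
\end{equation}
The Lipschitz bound also holds for $\tau$. We fix a point in each $[w]$ and write $G_w$ for the value of a function $G$ at that point.

Ergodic $F$-invariant measures $m'$ with $\int\tau\,dm'<\infty$ correspond to ergodic measures $\nu_\Sigma$ that charge $[a]$. The formulas of Abramov and Kac give
\begin{equation}\label{eq-abramov}
h(\nu)=\frac{h(m')}{\int\tau\,dm'},\qquad\nu(g)=\frac{\int\bar g\,dm'}{\int\tau\,dm'},\qquad\nu_\Sigma[a]\asymp\frac1{\int\tau\,dm'} .
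\end{equation}

Let $\cB$ be the space of Lipschitz functions on $Y$, and let $R$ be the transfer operator of $(F,m)$. Put
\[
\|G\|_w=\sup_{[w]}|G|+\Lip(G|_{[w]}),\qquad\|G\|_*=\sum_wm[w]\,\|G\|_w .
\]
Since $F$ is Gibbs--Markov with full branches, $R$ has a simple eigenvalue $1$ and a spectral gap on $\cB$, and
\begin{equation}\label{eq-op}
\|R(G\,\cdot)\|_{\cB\to\cB}\ll\|G\|_* ;
\end{equation}
see \cite{AD01}. If $\|G\|_*<\infty$ and $\int G\,dm=0$, then $v=\sum_{j\ge1}R^jG$ satisfies
\begin{equation}\label{eq-mart}
\|v\|_\cB\ll\|G\|_*,\qquad R(G+v-v\circ F)=0 .
\end{equation}

\section{Long excursions}\label{sec-loops}

We first show that measures close to $\hat\mu$ cannot avoid the symbol $a$. The first half of the proof is a Pliss-type argument as in \cite{BCS25}.

\begin{lemma}\label{lem-escape}
There are $c>0$ and an open neighbourhood $\cU$ of $\hat\mu$ among the invariant probability measures on $\hat M$ with the following property. If $\nu\in\cH$ and $\hat\nu\in\cU$, then $\nu$ has a symbolic lift, and every symbolic lift satisfies $\nu_\Sigma[a]\ge c$.
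\end{lemma}

\begin{proof}
It suffices to consider a sequence $\nu_k\in\cH$ with $\hat\nu_k\to\hat\mu$. Let $\eps$ be as in (H3). Take $A>0$ with $\|\Psi_{\pm1}\|\le e^A$, and $\zeta>0$ with $2\zeta(A+3\chi)\le\min\{\chi,\eps\}$. By Oseledets' theorem, for a large integer $n$ the open set
\[
O=\{(x,E,E'):\ \|\Psi_{-n}|_E\|<e^{-3\chi n},\ \|\Psi_n|_{E'}\|<e^{-3\chi n}\}
\]
has $\hat\mu(O)>1-\zeta/8$. The same holds for $\hat\nu_k$ when $k$ is large.

By the maximal ergodic theorem for $\hat\Phi_{\pm n}$, there is a set of $\hat\nu_k$-measure at least $3/4$ on which, for every $j\ge1$ and in both time directions, at most $\zeta j$ of the first $j$ iterates lie outside $O$. For such a point, cut the orbit segments in \eqref{eq-pesin} at the multiples of $n$. At most $2\zeta((|t|+u)/n+1)$ of the complete pieces fail to contract by $e^{-3\chi n}$. So both norms in \eqref{eq-pesin} are at most
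\[
K\exp\big(-3\chi u+2\zeta(A+3\chi)(|t|+u)\big)\le Ke^{-2\chi u+\eps|t|},
\]
with $K$ independent of $k$. Hence $\nu_k(B_{\eps,K})\ge3/4$. In particular $\nu_k$ is $\chi$-hyperbolic, so it has a symbolic lift. By (H3), any lifts $\nu_{k,\Sigma}$ give mass bounded below to the compact open set $\{x_0\in A_K\}$.

Since $\Sigma$ is locally compact, any vague limit point $\nu_\infty$ of these lifts is a non-zero finite invariant measure. For continuous $g\ge0$ on $M$,
\[
\int g_\Sigma\,d\nu_\infty\le\limsup_k\int g_\Sigma\,d\nu_{k,\Sigma}\le(\sup r)\int g\,d\mu .
\]
As $\mu$ is ergodic, the suspension of $\nu_\infty$ projects to a multiple of $\mu$. So almost every ergodic component of $\nu_\infty$ is a symbolic lift of $\mu$, and therefore equals $\mu_\Sigma$. Thus $\nu_\infty[a]>0$, and it follows that $\liminf_k\nu_{k,\Sigma}[a]>0$.
\end{proof}

From now on $\cU$ is fixed. We work with the following condition on an observable $\psi$, which will turn out to be equivalent to (S).
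\begin{itemize}
\item[\bf(S$'$)] There is $\delta>0$ such that $\hat\nu\in\cU$ for all $\nu\in\cH$ with $\cF(\nu)\ge-2\delta$ and $\nu(\psi)\ge\mu(\psi)-2\delta$.
\end{itemize}

Assume (S$'$), and subtract a constant so that $\mu(\psi)=0$. By \eqref{eq-mart}, we can add to $-\bar\psi$ the coboundary of a function in $\cB$ to obtain a function $X$ with
\[
RX=0,\qquad|X|\ll\tau,\qquad\sup_w\Lip(X|_{[w]})<\infty .
\]
Let $\cW_0$ be the set of loops $w$ such that $X\ge\delta\tau$ on all of $[w]$.

\begin{prop}\label{prop-gap}
Assume (S$'$). Then $\sum_{w\notin\cW_0}m[w]\,e^{c_0\tau_w}<\infty$ for some $c_0>0$.
\end{prop}

\begin{proof}
Suppose not. Then for each $k\ge1$ there is a finite set of loops $w\notin\cW_0$, all with $\tau_w>k$, over which $Z_k=\sum m[w]e^{\tau_w/k}\ge1$. Let $m_k$ be the Bernoulli measure on these loops with weights $m[w]e^{\tau_w/k}/Z_k$. By \eqref{eq-induced},
\[
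h(m_k)+\int\bar\phi\,dm_k\ge-\frac1k\int\tau\,dm_k-C,\qquad\int X\,dm_k\le\delta\int\tau\,dm_k+C .
\]
Also $\int\tau\,dm_k\ge k-C$. By \eqref{eq-abramov}, the corresponding measures $\nu_k\in\cH$ satisfy
\[
\cF(\nu_k)\to0,\qquad\liminf_k\nu_k(\psi)\ge-\delta,\qquad\nu_{k,\Sigma}[a]\to0 .
\]
By the first two properties, $\hat\nu_k\in\cU$ for large $k$. The third then contradicts Lemma~\ref{lem-escape}.
\end{proof}

\section{Asymptotics of $\cP(\phi+s\psi)$}\label{sec-pressure}

\subsection{Family of eigenvalues and proof of Theorem~\ref{thm-cone}}

We continue to assume (S$'$) and $\mu(\psi)=0$, and we write $Q=Q_\psi$. For small $s_1>0$, define
\[
R_{s,q}v=R(e^{-sX-q\tau}v)\qquad\text{on}\qquad D=\{(s,q):\ 0\le s\le s_1,\ |q|\le\delta s/2\}.
\]
For $(s,q)\in D$ we have
\begin{equation}\label{eq-sign}
\tfrac12\delta s\tau\le sX+q\tau\ll s\tau\ \text{ on loops in }\cW_0,\qquad|sX+q\tau|\le\tfrac12c_0\tau\ \text{ on all loops}.
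\end{equation}
By Proposition~\ref{prop-gap}, \eqref{eq-op} and dominated convergence, $R_{s,q}$ is a $C^1$ family of operators on $\cB$, up to the boundary of $D$. So it has a simple leading eigenvalue $\rho(s,q)$, which is $C^1$ on $D$, with
\begin{equation}\label{eq-deriv}
\rho(0,0)=1,\qquad\partial_s\rho(0,0)=0,\qquad\partial_q\rho(0,0)=-\tau^* .
\end{equation}

\begin{lemma}\label{lem-ident}
Assume (S$'$). Then $Q(s)=o(s)$, and $\rho(s,Q(s))=1$ for small $s\ge0$. Uniformly for $(s,q)\in D$,
\begin{equation}\label{eq-solve}
\rho(s,q)-1=(\tau^*+o(1))\,(Q(s)-q)\qquad\text{as }s\to0 .
\end{equation}
\end{lemma}

\begin{proof}
In the supremum $Q(s)=\sup_\nu\{\cF(\nu)+s\nu(\psi)\}$, only measures with a non-negative value matter. They satisfy $\nu(\psi)\ge0$ and $\cF(\nu)\ge-s\sup|\psi|$. For small $s>0$, (S$'$) and Lemma~\ref{lem-escape} show that they come from measures $m'$ as in \eqref{eq-abramov}.

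On the other hand, $\log\rho(s,q)$ is the Gurevich pressure of $\bar\phi-sX-q\tau$. By the variational principle and approximation by finite alphabets \cite[Theorems 2 and 3]{S99},
\[
\log\rho(s,q)=\sup_{m'}\ \big(\cF(\nu)+s\nu(\psi)-q\big)\int\tau\,dm',
\]
where $m'$ ranges over the ergodic measures with $\int\tau\,dm'<\infty$. Hence $\rho(s,q)>1$ if and only if $Q(s)>q$. By \eqref{eq-deriv}, $\rho(s,\cdot)$ is strictly decreasing and takes the value $1$ at a point $q=o(s)$. This point must be $Q(s)$. The mean value theorem gives \eqref{eq-solve}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-cone}]
Condition (S$'$) is open in the supremum norm, and it implies $\psi\in\cC$ by Lemma~\ref{lem-ident}. So (S$'$) implies that $\psi$ selects $\mu$. Also (S) implies (S$'$): counterexamples for $\delta=1/k$ would form a sequence violating (S).

Now let $\psi$ select $\mu$, and let $\nu_k$ be as in (S). For any $\psi'\in\cC$, the inequality $\cF(\nu_k)+s\nu_k(\psi')\le s\mu(\psi')+Q_{\psi'}(s)$ gives $\limsup_k\nu_k(\psi')\le\mu(\psi')$. Apply this to $\psi'=\psi\pm\zeta g$, with $g$ any observable and $\zeta>0$ small. It follows that $\nu_k(g)\to\mu(g)$, which proves (S).

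It remains to find one observable satisfying (S$'$). The invariant probability measures outside $\cU$ form a compact set $\mathcal K$. Since $\hat\mu$ is ergodic, it is an extreme point of the set of invariant probability measures. By Milman's theorem, it could lie in the closed convex hull of $\mathcal K$ only if it lay in $\mathcal K$. So the Hahn--Banach theorem gives a continuous $\psi$ with $\sup_{\xi\in\mathcal K}\int\psi\,d\xi<\int\psi\,d\hat\mu$. Any H\"older function uniformly close to $\psi$ satisfies (S$'$).
\end{proof}

\subsection{Expansions of finite order}

For the rest of this section and in the next, $\psi$ selects $\mu$ and $\mu(\psi)=0$. For $k\ge0$, let $e_k(x)=e^x-\sum_{j\le k}x^j/j!$. For $k\ge1$ with $\tau\in L^k(m)$, put
\[
\omega_k(s)=\int\min\{(s\tau)^k,(s\tau)^{k+1}\}\,dm .
\]
Then $s^{k+1}\ll\omega_k(s)=o(s^k)$.

\begin{lemma}\label{lem-rem}
Let $\tau\in L^k(m)$ with $k\ge1$. There are $c,C>0$ such that, for $(s,q)\in D$ and $G=-sX-q\tau$,
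\[
\|e_k(G)\|_*\le C\omega_k(s),\qquad(-1)^{k+1}\int e_k(G)\,dm\ge c\,\omega_k(s)-Cs^{k+1}.
\]
\end{lemma}

\begin{proof}
By Proposition~\ref{prop-gap} and \eqref{eq-sign}, the loops outside $\cW_0$ contribute $O(s^{k+1})$ to the norm, to the integral and to $\omega_k(s)$. On a loop in $\cW_0$ we have $-G\asymp s\tau_w$ and $\Lip(G|_{[w]})\ll s\ll s\tau_w$. Now use $e_k'=e_{k-1}$ and the fact that $(-1)^{j+1}e_j(-x)\asymp\min\{x^j,x^{j+1}\}$ for $x\ge0$.
\end{proof}

\begin{prop}\label{prop-exp}
\begin{itemize}
\item[(i)] If $X\equiv0$, then $Q$ vanishes near $0$. Otherwise
\[
\tau^*Q(s)\sim\rho(s,0)-1\sim\int e_1(-sX)\,dm\asymp\omega_1(s).
\]
\item[(ii)] If $\tau\in L^k(m)$, there are a polynomial $Q_k$ of degree at most $k$ and constants $c,C>0$ such that, for small $s$,
\[
c\,\omega_k(s)-Cs^{k+1}\le(-1)^{k+1}\big(Q(s)-Q_k(s)\big)\le C\omega_k(s).
\]
\end{itemize}
\end{prop}

\begin{proof}
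(i) If $X\equiv0$, then $\rho(s,0)=1$ and we apply \eqref{eq-solve}. Otherwise $\int e_1(-sX)\,dm\ge cs^2$, because $e_1\ge0$. Together with Lemma~\ref{lem-rem}, this gives $\int e_1(-sX)\,dm\asymp\omega_1(s)$.

Let $\xi_s\in\cB'$ be the leading eigenfunctional of $R_{s,0}$, with $\xi_s(1)=1$. It converges to $m$ in norm. Since $RX=0$,
\[
\rho(s,0)-1=\xi_s(R_{s,0}1-1)=\xi_s\big(R(e_1(-sX))\big)=\int e_1(-sX)\,dm+o(\omega_1(s)).
\]
Now apply \eqref{eq-solve} with $q=0$.

(ii) Let $p(s)=\sum_{j=2}^kp_js^j$ and $G_s=-sX-p(s)\tau$. Write $R_{s,p(s)}=A_s+E_s$, where
\[
A_s=\sum_{j\le k}\frac1{j!}R(G_s^j\,\cdot),\qquad E_s=R(e_k(G_s)\,\cdot).
\]
Since $\tau\in L^k$, $A_s$ is a polynomial in $s$ whose coefficients are bounded operators. Moreover $A_0=R$ and $\|E_s\|\ll\omega_k(s)$.

The leading eigenvalue $\rho(A)$ is an analytic function of the operator $A$ near $R$. Its derivative at $R$ is $E\mapsto\int E1\,dm$. Therefore
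\[
\rho(s,p(s))=\rho(A_s)+\int e_k(G_s)\,dm+O(s\,\omega_k(s)).
\]
The function $s\mapsto\rho(A_s)$ is analytic and has no linear term. Increasing $p_j$ by $b$ changes it by $-b\tau^*s^j+O(s^{j+1})$. So we can choose $p_2,\dots,p_k$ successively to get $\rho(A_s)=1+O(s^{k+1})$. Call the resulting polynomial $Q_k$. By \eqref{eq-solve},
\[
(\tau^*+o(1))\big(Q(s)-Q_k(s)\big)=\int e_k(G_s)\,dm+O(s^{k+1}),
\]
and Lemma~\ref{lem-rem} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-tail}(a) and (b)]
Part (a) is Proposition~\ref{prop-exp}(i).

Put $k_0=\lceil\beta\rceil-1$. The condition on $\tau$ in (b) gives $\tau\in L^{k_0}$ and $\omega_{k_0}(s)\ll s^\beta$. Hence $Q=Q_{k_0}+O(s^\beta)$.

Conversely, suppose that $Q=p+O(s^\beta)$. Let $k\le k_0$ be maximal with $\tau\in L^k$; note that $k\ge1$. Since $Q-Q_k=o(s^k)$, the polynomials $p$ and $Q_k$ agree to order $k$. Proposition~\ref{prop-exp}(ii) then gives $\omega_k(s)\ll s^{\min\{k+1,\beta\}}$. If $k+1\le\beta$, monotone convergence shows that $\tau\in L^{k+1}$, and maximality of $k$ forces $k+1=\beta$. Otherwise $k<\beta<k+1$, and $m(\tau>1/s)\le\omega_k(s)\ll s^\beta$.
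\end{proof}

\subsection{The analytic case}

Pringsheim's theorem does not apply directly, because $Q$ is defined implicitly and the eigenfunctions vary with $s$. We restore positivity by a change of variable and then use majorants.

\begin{proof}[Proof of Theorem~\ref{thm-tail}(c)]
If $\tau$ has an exponential tail, then $\rho$ is holomorphic near $(0,0)$. The conclusion follows from Lemma~\ref{lem-ident} and the implicit function theorem.

Conversely, suppose that $Q(s)=\sum_{j\ge2}q_js^j$ is given by a convergent series for small $s\ge0$. By (b), all moments of $\tau$ are finite. Hence $\Delta=R_{s,Q(s)}-R$ is $C^\infty$ in $s\ge0$, and its Taylor series at $0$ is obtained by expanding $e^{-sX-Q(s)\tau}-1$.

Let $v$ be the fixed vector of $R_{s,Q(s)}$ with $\int v\,dm=1$. It satisfies $(I-R)(v-1)=\Delta v$. Thus $\int\Delta v\,dm=0$ and $v=1+S\Delta v$, where $S$ is the projection onto functions of mean zero followed by $(I-R)^{-1}$. This yields an identity between formal Taylor series:
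\begin{equation}\label{eq-formal}
\int\Delta1\,dm=-\sum_{j\ge1}\int\Delta(S\Delta)^j1\,dm .
\end{equation}

{\bf Change of variable:} Put $Q^+(u)=\sum_j|q_j|u^j$. Let $u=u(z)$ be the analytic solution of
\[
\delta u=z+Q^+(u),\qquad u(0)=0 .
\]
By recursion, its coefficients are non-negative. We substitute $s=-u(z)$ in \eqref{eq-formal}. Then $\Delta=R((e^G-1)\,\cdot)$, with $G=uX-Q(-u)\tau$. For $w\in\cW_0$,
\[
G_w=z\tau_w+(X_w-\delta\tau_w)\,u+\tau_w\big(Q^+(u)-Q(-u)\big),
\]
and each of the three terms has non-negative coefficients in $z$. So the formal series
\[
H(z)=\sum_{w\in\cW_0}m[w]\,(e^{G_w}-1)
\]
has finite coefficients, which dominate those of $\sum_{w\in\cW_0}m[w](e^{z\tau_w}-1)$. By Proposition~\ref{prop-gap}, it suffices to show that $H$ has a positive radius of convergence.

{\bf Majorants:} Write $A\preceq A'$ if each coefficient of $A$ is bounded in norm by the corresponding coefficient of $A'$. On a loop $w\in\cW_0$,
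\[
e^G-1=(e^{G_w}-1)+e^{G_w}(e^{G-G_w}-1).
\]
The norm $\|\cdot\|_w$ is submultiplicative, and $\|X-X_w\|_w$ and $\|\tau-\tau_w\|_w$ are uniformly bounded. So $e^{G-G_w}-1$ has a convergent majorant that vanishes at $0$ and does not depend on $w$. By Proposition~\ref{prop-gap}, the part of $e^G-1$ on loops outside $\cW_0$ also has such a majorant, in the norm $\|\cdot\|_*$. Hence there is a convergent series $B$, with non-negative coefficients and $B(0)=0$, such that
\[
\int\Delta1\,dm-H\preceq(1+H)B,\qquad\Delta\preceq C\big(H+(1+H)B\big).
\]
After increasing $C$, \eqref{eq-formal} gives $H\preceq\Theta(z,H)$, where
\[
\Theta(z,y)=(1+y)B(z)+\frac{J^2}{1-J},\qquad J=C\big(y+(1+y)B(z)\big).
\]
The series $\Theta$ converges near the origin and has non-negative coefficients, and $\Theta(0,0)=\partial_y\Theta(0,0)=0$. By the implicit function theorem, there is an analytic $H^*$ with $H^*(0)=0$ and $H^*=\Theta(z,H^*)$. The coefficient of $z^j$ in $\Theta(z,H)$ is a polynomial, with non-negative coefficients, in the coefficients of $H$ of order less than $j$. By induction, $H\preceq H^*$.
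\end{proof}

\section{Pressure function and limit theorems}\label{sec-limit}

For a function $G$ on $Y$, write $G_n=\sum_{j<n}G\circ F^j$. We pass from $F$ to the flow as in \cite{MT04,Z07}, using a maximal inequality that requires no regular variation.

\begin{lemma}\label{lem-lift}
Let $g$ be an observable with $\mu(g)=0$. Let $s=s(T)\to0^+$ satisfy $T\omega_1(s)\ll1$, and put $n=\lfloor T/\tau^*\rfloor$. Then $sg_T$ is tight. If $s\bar g_n\to^dW$ on $(Y,m)$ along a sequence of times, then $sg_T\to^dW$ on $(M,\mu)$ along that sequence.
\end{lemma}

\begin{proof}
We first show that, for all $N\ge1$,
\begin{equation}\label{eq-max}
s\int\max_{j\le N}|\bar g_j|\,dm\ll N\omega_1(s)+\sqrt{N\omega_1(s)} .
\end{equation}
Write $\bar g=G'+G''$, where $G'$ and $G''$ are the centred restrictions of $\bar g$ to the loops with $\tau_w\le1/s$ and $\tau_w>1/s$ respectively. Then $s\|G''\|_{L^1}\ll\omega_1(s)$, which accounts for the first term. Next, $\|G'\|_*\ll1$ and $s^2\|G'\|_{L^2}^2\ll\omega_1(s)$. By \eqref{eq-mart}, $G'$ is a reverse martingale difference up to a uniformly bounded coboundary. Doob's inequality and the bound $s^2\ll\omega_1(s)$ give the second term.

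Now choose a point at random in the suspension of $\mu_\Sigma$. Let $t_0$ be the time of its first visit to $[a]\times\{0\}$, and let $y\in Y$ be the sequence of loops that follows. The law of $y$ is absolutely continuous with respect to $m$. Let $N_T$ be the number of loops completed between times $t_0$ and $T$, and let $t_1(T)$ be the time elapsed at $T$ since the last visit. Then
\begin{equation}\label{eq-ends}
|g_T-\bar g_{N_T}(y)|\ll1+t_0+t_1(T).
\end{equation}
The right-hand side is tight, since the law of $t_1(T)$ does not depend on $T$. By the ergodic theorem, $N_T/n\to1$ almost surely. By \eqref{eq-max} and stationarity, $s\max_{|j-n|\le\zeta n}|\bar g_j-\bar g_n|$ has $L^1(m)$-norm $O(\sqrt\zeta)$. Hence $s(g_T-\bar g_n(y))\to0$ in probability.

Finally, $s\bar g_n$ is tight by \eqref{eq-max}. Its distributional limits are the same for all initial laws that are absolutely continuous with respect to $m$, by Eagleson's theorem \cite{Z07}.
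\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-limit}]
If $Q$ vanishes near $0$, then $X\equiv0$ by Proposition~\ref{prop-exp}(i). So $\bar\psi_n$ is bounded, and $S_T$ is tight by \eqref{eq-ends}. Otherwise $Q\asymp\omega_1$, and $Q$ is strictly increasing by convexity. Thus $s_T$ is well defined, $s_T\to0$ and $T\omega_1(s_T)\asymp1$.

(a) Since $\omega_1(us)\le\max\{u,u^2\}\omega_1(s)$, the convex functions $u\mapsto TQ(us_T)$ are bounded on compact sets as $T\to\infty$. So every sequence of times has a subsequence along which they converge to a function $\Lambda$. We have $\Lambda(1)=1$ and $0\le\Lambda(u)\le u$ on $[0,1]$.

Consider such a subsequence, with $n=\lfloor T/\tau^*\rfloor$. By the spectral gap and Proposition~\ref{prop-exp}(i),
\[
\int e^{-us_TX_n}\,dm=\int R_{us_T,0}^n1\,dm=\rho(us_T,0)^n(1+o(1))\to e^{\Lambda(u)}\qquad(u>0).
\]
The bound at $2u$ gives uniform integrability at $u$. Hence every vague limit point of the laws of $-s_TX_n$ has Laplace transform $e^{\Lambda(u)}$ on $u>0$. Letting $u\to0$ shows that it is a probability measure, and the transform determines it. Since $\bar\psi_n+X_n$ is bounded, Lemma~\ref{lem-lift} gives $s_TS_T\to^dW$ with $\E\,e^{uW}=e^{\Lambda(u)}$. As $\Lambda$ and the law of $W$ determine each other, (a) follows.

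(b) If $Q$ is regularly varying with index $\beta>1$, then $TQ(us_T)\to u^\beta$ and (a) applies. The bound $s^2\ll Q(s)$ shows that $\beta\le2$.

Conversely, suppose that $S_T/b(T)\to^dZ$ with $Z$ non-constant. Tightness of $s_TS_T$ forces $b(T)s_T$ to be bounded. By (a), every limit point $c$ of $b(T)s_T$ satisfies $\E\,e^{cZ}=e$. The left-hand side is convex in $c$ and equals $1$ at $c=0$, so this equation has only one solution $c\ge0$, and it is positive. Hence $b(T)s_T\to c$ and $s_TS_T\to^dcZ$. By (a) again, $Q(us_T)/Q(s_T)$ converges for every $u>0$. For $s_{T+1}\le s\le s_T$ we have
\[
TQ(us_{T+1})\le Q(us)/Q(s)\le(T+1)Q(us_T),
\]
so $Q$ is regularly varying. Its index is at least $1$ by convexity. Index $1$ would give $\E\,e^{ucZ}=e^u$, and then $Z$ would be constant.

(c) If $Q(s)\sim\sigma^2s^2/2$, apply (b) and note that $G_2$ has law $N(0,2)$. Conversely, the argument in (b) with $b(T)=\sqrt T$ gives $Ts_T^2\to2/\sigma^2$. Since $Q$ is monotone, this means $Q(s)\sim\sigma^2s^2/2$.
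\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-all}]
Part (a) is Lemma~\ref{lem-lift} with $s=s_T$.

In (b), $\tau\in L^2$ by Theorem~\ref{thm-tail}(b). For centred $g$, \eqref{eq-mart} and the martingale CLT apply to $\bar g$. We conclude by Lemma~\ref{lem-lift} with $s=T^{-1/2}$.

In (c), $\Sigma$ is a Young tower with height $\tau$, on which $g\circ\hat\pi$ and $g'\circ\hat\pi$ are H\"older. Theorem~\ref{thm-tail} gives the tail. For aperiodic towers, a tail $O(t^{-\beta})$ gives correlations $O(n^{-(\beta-1)})$, and an exponential tail gives exponential decay; see \cite{Y99}, and \cite{KKM} for the invertible case. If the period is $d$, apply this to $\sigma^d$ on one cyclic class. The normalised measure on that class projects to $\mu$, because $\mu$ is mixing.

In (d), $\cC$ is the whole space. So the zero observable selects $\mu$, and $\tau$ has an exponential tail by Theorem~\ref{thm-tail}(c). For centred $g$, Lemma~\ref{lem-ident} applied to $g$ and $-g$ shows that $\cP(\phi+sg)$ is the same analytic implicit function on both sides of $0$.
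\end{proof}

\appendix

\section{Checking (S) for SRB measures in low dimension}\label{sec-srb}

We assume the setting of Theorem~\ref{thm-temp}. Write $\lambda(\nu)=-\nu(\phi)$ for the positive exponent of $\nu\in\cH$, and put $\lambda=\lambda(\mu)$. We use Pesin theory as in \cite{BP07}. The theorem will follow from the next result.

\begin{prop}\label{prop-srb}
Let $\nu_k\in\cH$ converge to a measure $\nu$ on $M$. If $h(\nu_k)$ and $\lambda(\nu_k)$ both converge to $\ell>0$, then $\nu\ge(\ell/\lambda)\,\mu$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm-temp}]
Let $\nu_k$ be as in (S) with $\psi=-\phi$. After passing to a subsequence, Proposition~\ref{prop-srb} applies with $\ell\ge\lambda$. So $\nu_k\to\mu$ and $\lambda(\nu_k)\to\lambda$. The sum of the two exponents is the integral of a continuous function, so the negative exponents converge as well. Every invariant measure over $\mu$ on the projective bundle of $\cN$ is a convex combination of the lifts by $E^u$ and $E^s$, and is therefore determined by its mean expansion rate. It follows that $\hat\nu_k\to\hat\mu$.
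\end{proof}

\subsection{Subdividing curves}

Embed $M$ isometrically in a Euclidean space. Given an integer $\kappa\ge2$, call an immersed curve $\gamma:[0,1]\to M$ \emph{bounded} if $\|\gamma^{(i)}\|_\infty\le\min|\gamma'|$ for $2\le i\le\kappa$. Its speed then varies by a factor of at most $2$. Restrictions of curves to subintervals are always reparametrised affinely by $[0,1]$; this preserves boundedness. The following is a form of Burguet's reparametrisation lemma \cite{B12,B24}.

\begin{lemma}\label{lem-yomdin}
For every $\eta>0$ there are $\kappa,p\in\N$ and $\eps>0$ with the following property for $f=\Phi_p$. If $\gamma$ is bounded with speed at most $\eps$, then $[0,1]$ can be cut into at most $e^{\eta p}$ intervals of length at most $1/2$, on each of which $f\circ\gamma$ is bounded.
\end{lemma}

\begin{proof}
Let $K=\max\{2,\|Df\|,\|Df^{-1}\|\}\le e^{Cp}$ and $v=\min|\gamma'|$. The speed of $f\circ\gamma$ lies in $[v/K,2Kv]$. The chain rule gives $|(f\circ\gamma)^{(\kappa)}|\le Kv+O_{f,\kappa}(v^2)\le2Kv$ if $\eps$ is small.

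Cut $[0,1]$ into intervals of length at most $(20K^2)^{-1/(\kappa-1)}$. On each of them, $(f\circ\gamma)'$ is within $v/(10K)$ of its Taylor polynomial $P$ of degree $\kappa-2$. Unless $|P|$ is constant, cut again at the $O(\kappa\log K)$ points where $|P|^2$ is an integer power of $4$. On each resulting piece, the speed varies by a factor of at most $3$, and the $\kappa$-th derivative is at most the minimal speed. By interpolation, the intermediate derivatives are at most $C_\kappa$ times the minimal speed. Cutting into $\lceil C_\kappa\rceil+1$ equal parts gives bounded curves.

The total number of intervals is $O_\kappa(K^{2/(\kappa-1)}\log K)$. It remains to choose $\kappa$ large, then $p$ large, and then $\eps$ small.
\end{proof}

\subsection{Proof of Proposition~\ref{prop-srb}}

Fix $\eta>0$, and take $f=\Phi_p$, $K$ and $\eps$ from Lemma~\ref{lem-yomdin} and its proof. We follow an unstable curve and record the times at which it reaches size $\eps$, as in \cite{B24}. Because the dimension of $\nu_k$ along the curve is close to $1$, this measure looks like length at most scales, in the spirit of the local entropy averages of \cite{HS12}.

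\medskip
{\bf Step 1: nested partitions.}
By \cite{LY85}, the conditional measures of $\nu_k$ on unstable curves have exact dimension $h(\nu_k)/\lambda(\nu_k)$. So we can find numbers $d_k<1$ with $d_k\to1$, a bounded curve $\Gamma$ of speed at most $\eps$ in the unstable manifold of a $\nu_k$-typical point, and a probability measure $\PP_k$ on $[0,1]$, such that $\Gamma(t)$ is $\nu_k$-typical for $\PP_k$-almost every $t$ and
\begin{equation}\label{eq-frostman}
\PP_k(I)\le C_k|I|^{d_k}\qquad\text{for all intervals }I .
\end{equation}

Starting with $\mathcal I_0=\{[0,1]\}$, we define partitions $\mathcal I_j$ of $[0,1]$ into intervals on which $f^j\circ\Gamma$ is bounded with speed at most $\eps$. First refine $\mathcal I_{j-1}$ to a partition $\mathcal I_j'$ by Lemma~\ref{lem-yomdin}. If $f^j\circ\Gamma$ has maximal speed $v$ on an element of $\mathcal I_j'$, cut that element into $\lceil v/\eps\rceil\le\lceil K\rceil$ equal parts. This gives $\mathcal I_j$. Whenever this second cut is non-trivial, the new curves have speed at least $\eps/4$.

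Let $I_j$ and $I_j'$ be the elements containing $t$, and put
\[
a_j=\log\frac{|I_{j-1}|}{|I_j'|}\ge\log2,\qquad c_j=\log\frac{|I_j'|}{|I_j|},\qquad v_j=|I_j|\,|(f^j\circ\Gamma)'(t)| .
\]
The numbers $c_j$ lie in a fixed finite set. We have $v_j\le\eps$, and $v_j\ge\eps/4$ if $c_j>0$. The logarithmic expansion along the curve at step $j$ is
\begin{equation}\label{eq-balance}
L_j:=\log\frac{|(f^j\circ\Gamma)'(t)|}{|(f^{j-1}\circ\Gamma)'(t)|}=a_j+c_j+\log v_j-\log v_{j-1}.
\end{equation}

{\bf Step 2: relative entropy.}
For a partition $\mathcal I$, let $D(\mathcal I)=\sum_{I\in\mathcal I}\PP_k(I)\log(\PP_k(I)/|I|)$. This quantity increases under refinement. By \eqref{eq-frostman},
\[
D(\mathcal I_n)\le(1/d_k-1)\log\#\mathcal I_n+O_k(1).
\]
Here $\log\#\mathcal I_n\ll n$, uniformly in $k$. So if $n_k\to\infty$ fast enough, then $D(\mathcal I_{n_k})=o(n_k)$. Write $\E_k$ for expectation under $\PP_k$. The difference $D(\mathcal I_j')-D(\mathcal I_{j-1})$ equals $\E_ka_j$ minus the conditional entropy of $\mathcal I_j'$ given $\mathcal I_{j-1}$. That entropy is at most $\eta p$. Hence
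\[
\frac1{n_k}\sum_{j\le n_k}\E_ka_j\le\eta p+o(1).
\]
For $n_k$ growing fast enough we also have $n_k^{-1}\sum_{j\le n_k}\E_kL_j\to p\ell$ and $\log\min v_0=o(n_k)$. Summing \eqref{eq-balance} gives
\begin{equation}\label{eq-cuts}
\liminf_k\frac1{n_k}\sum_{j\le n_k}\E_kc_j\ge p(\ell-\eta).
\end{equation}
We may assume in addition that the $\PP_k$-average of the empirical measures of the orbits of $\Gamma(t)$, up to time $pn_k$, converges to $\nu$.

\medskip
{\bf Step 3: a stationary limit.}
Let $\gamma_j$ be the restriction of $f^j\circ\Gamma$ to $I_j$. Let $t_j\in[0,1]$ be the relative position of $t$ in $I_j$, and let $\xi_j$ be the tangent line to $\gamma_j$ at $x_j=\gamma_j(t_j)$. With the $C^1$ topology on curves, $(\gamma_j,t_j,\xi_j,c_j)$ takes values in a compact space independent of $k$. Shift the index by a uniformly chosen integer in $[1,n_k]$, and let $k\to\infty$ along a subsequence. We obtain a stationary process indexed by $\mathbb Z$, with law $\PP$, for which we keep the same notation. It satisfies $\xi_j=Df\,\xi_{j-1}$, and we put $L_j=\log\|Df|_{\xi_{j-1}}\|$. Moreover:
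\begin{itemize}
\item[(i)] $t_0$ is uniform on $[0,1]$ and independent of $(\gamma_0,c_0)$.
\item[(ii)] If $c_0>0$, then $\gamma_0$ has speed at least $\eps/4$ and is tangent to $\xi_0$, and $f^{-i}\circ\gamma_0$ has length at most $2^{-i}\eps$ for all $i\ge0$.
\item[(iii)] If $i<j$ and $c_i,c_j>0$, then $\sum_{i<l\le j}L_l\ge\sum_{i<l\le j}(c_l+\log2)-\log4$.
\end{itemize}

Indeed, (ii) and (iii) are closed conditions that hold before the limit, by $|I_j|\le2^{-i}|I_{j-i}|$ and \eqref{eq-balance}. For (i), fix $i\ge1$. The difference $D(\mathcal I_{j+i})-D(\mathcal I_j)$ is the mean relative entropy of $\PP_k(\cdot\mid I_j)$ with respect to normalised length, computed on the partition $\mathcal I_{j+i}$. Its average over $j\le n_k-i$ is $O(iD(\mathcal I_{n_k})/n_k)$, which tends to $0$. By Pinsker's inequality, the two measures are asymptotically equal on $\mathcal I_{j+i}$. The elements of this partition have relative length at most $2^{-i}$ in $I_j$. Letting $i\to\infty$ proves (i).

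The law of $x_0$ is $f$-invariant. So almost surely $x_0$ is Lyapunov regular and generic for an ergodic $\Phi_t$-invariant measure $\mu_{x_0}$ with the same exponents. By the last sentence of Step 2, $\nu=\E\,\mu_{x_0}$.

Let $\Omega$ be the shift-invariant event that $c_j>0$ for some $j$. By recurrence, (iii) and the ergodic theorem, $\xi_0$ has a positive exponent almost surely on $\Omega$. For the same reasons, and by \eqref{eq-cuts},
\begin{equation}\label{eq-omega}
\E(L_0\,1_\Omega)\ge\E(c_0\,1_\Omega)=\E\,c_0\ge p(\ell-\eta).
\end{equation}

{\bf Step 4: $\mu_{x_0}=\mu$ almost surely on $\Omega$.}
By stationarity, it suffices to prove this on the event $\{c_0>0\}$.

We first exclude zero entropy. An $f$-invariant measure of zero entropy is carried by a Borel set containing no two distinct points whose $i$-th preimages are $2^{-i}\eps$-close for all $i\ge0$. To see this, take finite partitions with diameter tending to $0$, such that the $2^{-i}\eps$-neighbourhoods of their boundaries have summable measure. By the Borel--Cantelli lemma, two such points have the same itinerary in the remote past. When the entropy is zero, the remote past almost surely determines the whole itinerary.

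Apply this to the zero entropy part of the law of $x_0$. By (ii), the curve $\gamma_0$ meets the resulting set in at most one point. By (i), $x_0$ almost surely misses it. So on $\{c_0>0\}$ the measure $\mu_{x_0}$ has positive entropy. Since $\cN$ has rank two, Ruelle's inequality shows that $\mu_{x_0}$ is hyperbolic. As $\xi_0$ has a positive exponent, $\gamma_0$ is transverse at $x_0$ to the stable manifold of the orbit of $x_0$.

Suppose now that $\PP(c_0>0,\ \mu_{x_0}\ne\mu)>0$. By (i) and Fubini's theorem, there is a curve $\gamma$ in the support of the law of $\gamma_0$ with a subset of positive length as follows: its points lie in a single Pesin block, are generic for measures other than $\mu$, and have stable manifolds transverse to $\gamma$. By absolute continuity of the stable holonomy, every curve that is $C^1$-close to $\gamma$ contains a set of positive length of points that are not generic for $\mu$.

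However, $\gamma$ is a $C^1$-limit of curves in unstable manifolds of $\nu_k$-typical points. Since $\nu_k\in\cH$, the inclination lemma \cite{BCS22a,BCL} shows that each of these is a $C^1$-limit of curves lying in the unstable manifold of a $\mu$-typical orbit and transverse to the flow. Almost every point of such a curve is generic for $\mu$, because the unstable conditional measures of an SRB measure are equivalent to length \cite{LY85}. This is a contradiction.

\medskip
{\bf Step 5: conclusion.}
On $\Omega$, the exponent of $\xi_0$ is positive and $\mu_{x_0}=\mu$, so this exponent equals $\lambda$. Hence \eqref{eq-omega} reads $\lambda\,\PP(\Omega)\ge\ell-\eta$. Therefore
\[
\nu=\E\,\mu_{x_0}\ge\PP(\Omega)\,\mu\ge\frac{\ell-\eta}{\lambda}\,\mu .
\]
Since $\eta>0$ was arbitrary, the proposition follows.\qed

\end{document}
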